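\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\k{\mathsf{k}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\Gm{\mathbb{G}_m}
\def\cO{\mathcal{O}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\title{Group Actions and the Resolution Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a scheme on which every coherent sheaf is a quotient of a vector bundle, and let a linear algebraic group $G$ act on $X$. Totaro asked whether every equivariant coherent sheaf is then a quotient of an equivariant vector bundle. We show that the answer is no in every characteristic: an explicit complete toric threefold has the resolution property, although all of its toric vector bundles are trivial. In characteristic zero, for proper schemes with an ample family of line bundles, we show that the connected groups for which the answer is always yes are exactly the semisimple ones. Our estimates use Bogomolov's inequality, which we reprove by averaging Riemann--Roch over the chambers of constancy of conic modules.
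\end{abstract}

\maketitle

\section{Introduction}

Consider a separated scheme $X$ of finite type over an algebraically closed field $\k$. It has the \textbf{resolution property} if each coherent sheaf on $X$ is a quotient of a vector bundle. By a classical theorem of Kleiman and Illusie, this holds whenever $X$ has an \textbf{ample family of line bundles}, that is, whenever $X$ is covered by affine open sets $X_s=\{s\neq 0\}$, with each $s$ a section of some line bundle.

When a linear algebraic group $G$ acts on $X$, one wants the same statement for equivariant sheaves. This is the resolution property for the quotient stack $[X/G]$. The basic result is due to Thomason \cite{Tho87} (see \cite[Theorem 2.1]{Tot04}): \emph{the stack $[X/G]$ has the resolution property if $X$ has an ample family of equivariant line bundles, or if $X$ is normal and has an ample family of line bundles.} Totaro asked whether these hypotheses can be dispensed with \cite[Question 3]{Tot04}: \emph{if $X$ has the resolution property, does $[X/G]$ have it as well?}

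In this paper we answer Totaro's question in the negative.

\begin{thm}\label{main}
There is a complete normal toric threefold $X$ over $\k$, with torus $T$, such that
\begin{enumerate}
\item every $T$-equivariant vector bundle on $X$ is trivial, and
\item $X$ has the resolution property.
\end{enumerate}
In particular, $[X/T]$ does not have the resolution property.
\end{thm}

The rays of the fan of $X$ are spanned by the cyclic permutations of $(\pm21,\pm5,\pm1)$. Part (1) settles the existence problem for toric vector bundles on complete toric threefolds studied by Payne \cite{Pay09}, who found threefolds with no nontrivial toric bundles of rank at most three. Dimension three is the least possible, since complete toric surfaces are projective.

Theorem \ref{main} shows that the ample family in Thomason's theorem cannot be weakened to the resolution property. Our second result shows that normality cannot be dropped either, and identifies the groups for which it matters.

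\begin{thm}\label{groups}
Let $G$ be a connected linear algebraic group over $\k$.
\begin{enumerate}
\item Suppose that $G$ has a nontrivial character, or that $\operatorname{char}\k=0$ and $G$ is not semisimple. Then $G$ acts on a proper three-dimensional scheme $Z$ with an ample family of line bundles, in such a way that $[Z/G]$ does not have the resolution property. In the first case $Z$ can be taken reduced.
\item Suppose that $\operatorname{char}\k=0$ and $G$ is semisimple. Then $[Z/G]$ has the resolution property for every action of $G$ on a proper scheme $Z$ with an ample family of line bundles.
\end{enumerate}
\end{thm}

Two cases of Totaro's question are not decided by our methods.
\begin{itemize}
\item Does $[X/G]$ have the resolution property whenever $X$ is quasi-projective, but not necessarily normal?
\item Is the answer positive for semisimple $G$ when $X$ has no ample family of line bundles?
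\end{itemize}

\subsection{The proof: Splitting types on toric surfaces}
The difficulty is to control vector bundles of all ranks at once. For two supporting steps, we use the idea behind the work of Faber, Muller and Smith on non-commutative resolutions \cite{FMS19}. Translating the cone of a toric algebra by a \emph{real} vector gives a conic module, in the sense of Bruns and Gubeladze \cite{BG03}, and all of these modules should be used together, indexed by the chambers of constancy in a real torus. On a complete toric surface, the average of $\chi(F\otimes A)$ over the conic sheaves $A$ is exactly $\ch_2(F)$. This gives Bogomolov's inequality for nef polarizations in any characteristic. The complex attached to a single chamber handles the case of equality.

Now let $E$ be a vector bundle on a complete toric variety, with $\ch_1(E)$ and $\ch_2(E)$ numerically zero. For a one-parameter subgroup $u$, let $\nu(u)$ be the Euclidean length of the splitting type of $E$ on a general orbit of $u$. The Contraction Lemma (Lemma \ref{contraction}) states that
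\[
\nu(u)\leq 4\,\nu(v)\quad\text{whenever $v+u$ and $v-u$ lie in a common cone of the fan.}
\]
The constant does not depend on the rank. Three long, thin cones placed in a cycle then force $\nu=0$, and $E$ is trivial. In each of our examples, the role of the group is to make $\ch_1$ and $\ch_2$ vanish for equivariant bundles.

\subsection{Relation with earlier work}
Totaro gave a positive answer to his question for $\Gm$ acting on a nodal cubic, a case outside Thomason's theorem \cite{Tot04}. Obstructions to linearizing line bundles on non-normal schemes are studied by Brion \cite{Bri15}. Part (2) of Theorem \ref{groups} is an elementary complement to part (1), and follows Mumford's method of linearization \cite[Chapter 1, \S3]{MFK94}.

Payne's examples rest on an enumeration of branched covers of a fan of bounded degree. Gharib and Karu \cite{GK12} and Cristancho \cite{Cri26} continued the study of the existence problem through equivariant Chern classes. Katz and Payne \cite{KP08} showed that Chow cohomology classes of a singular toric threefold need not lift to equivariant ones, which is the phenomenon we exploit. Perling and Schr\"oer \cite{PS17} constructed nontrivial bundles, not required to be equivariant, on all complete toric threefolds. Like them, and like Schr\"oer and Vezzosi \cite{SV04}, we produce bundles by descent from a modification. Theorem \ref{main} also corrects an observation in the introduction of \cite{Pay09}; see Remark \ref{payne}.

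Bogomolov's inequality itself is classical \cite{Bog78}; see \cite{Lan04} for positive characteristic. Inequalities of this type are derived from the toric Frobenius map in \cite{BMSZ17}. The idea of obstructing resolutions by combining stability with the vanishing of Chern classes goes back to Voisin's work on complex tori \cite{Voi02}.

\subsection{Outline of the paper}
Section \ref{toric} fixes notation, and Section \ref{conic} treats conic sheaves on surfaces. The main technical work is in Section \ref{splitting}, where we prove the Contraction Lemma and deduce a triviality criterion. The two parts of Theorem \ref{main} are proved in Sections \ref{threefold} and \ref{resolving}, and Theorem \ref{groups} in Section \ref{divisorial}.

\section{Toric Varieties and Null Bundles}\label{toric}

We follow the conventions of \cite{Ful93}. Thus $N$ is a lattice with dual $M$, the torus is $T=N\otimes\Gm$, and a cone $\sigma$ of a fan in $N_\RR$ gives an affine chart $U_\sigma$. An element $u\in N$ is regarded as a one-parameter subgroup $\lambda\mapsto u(\lambda)$. Vector bundles have finite rank, and a \textbf{toric vector bundle} is a $T$-equivariant one.

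\begin{defn}
A vector bundle $E$ on a complete variety $X$ is \textbf{null} if $\deg\ch_i(\varphi^*E)=0$ for every morphism $\varphi\colon B\to X$ from a smooth projective variety $B$ of dimension $i\in\{1,2\}$.
\end{defn}

\begin{lemma}\label{localization}
Let $X$ be a complete toric variety with a toric resolution $\widetilde X$. Let $T'\to T$ be a homomorphism of tori such that $T'$ has finitely many fixed points on $\widetilde X$, and let $E$ be a $T'$-equivariant vector bundle on $X$. Suppose that the polynomials $\sum w$ and $\sum w^2$, where $w$ runs over the weights of $T'$ on the fiber $E_p$, are the same for all $T$-fixed points $p\in X$. Then $E$ is null.
\end{lemma}

\begin{proof}
The Chow group $A_i(X)$ is generated by the images of the $i$-dimensional orbit closures $V\subset\widetilde X$, which are smooth. The fixed points of $T'$ on $\widetilde X$ are fixed by $T$, being finite in number. Write $e_p$ for the product of the tangent weights of $V$ at a fixed point $p$. For $i=1,2$, the Bott residue formula \cite{EG98} gives
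\[
i!\int_V\ch_i(E)=\sum_p\frac{\sum w^i}{e_p}=\Big(\sum w^i\Big)\int_V1=0.\qedhere
\]
\end{proof}

\section{Conic Sheaves on Toric Surfaces}\label{conic}

Throughout this section, $S$ is a smooth complete toric surface, with primitive ray generators $n_i$, invariant curves $D_i$, and canonical class $K=-\sum D_i$.

\subsection{Averaging over the chambers}
Fix a real divisor $\xi=\sum\xi_iD_i$.

\begin{defn}
The \textbf{conic sheaf} defined by $\theta\in M_\RR$ is
\[
A^\xi_\theta=\cO_S\Big(\sum_i\big\lfloor\xi_i-\langle\theta,n_i\rangle\big\rfloor D_i\Big).
\]
\end{defn}

On a chart $U_\sigma$, its sections are spanned by the monomials in a real translate of $\sigma^\vee$, so they form a conic module as in \cite[\S3]{FMS19}. The isomorphism class of $A^\xi_\theta$ depends only on the image of $\theta$ in $M_\RR/M$, and it is constant on each of finitely many polyhedral \textbf{chambers of constancy}. We give this torus total volume one. The integral below is thus a finite sum over the chambers, weighted by their volumes.

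\begin{prop}\label{average}
For every coherent sheaf $F$ of rank $r$ on $S$,
\[
\int_{M_\RR/M}\chi(F\otimes A^\xi_\theta)\,d\theta=\ch_2(F)+c_1(F)\cdot\xi+\frac r2\,\xi^2.
\]
\end{prop}

\begin{proof}
Let $f_i=f_i(\theta)$ be the fractional part of $\xi_i-\langle\theta,n_i\rangle$. The numerical class of $A^\xi_\theta$ is $\xi-\sum f_iD_i$. Each $f_i$ is uniformly distributed in $[0,1)$. If $i\neq j$ and $D_i\cdot D_j\neq0$, then $n_i,n_j$ is a basis of $N$, so $f_i$ and $f_j$ are independent. Therefore
\[
\int e^{-\sum f_iD_i}\,d\theta=\prod_i\frac{1-e^{-D_i}}{D_i}=\td(S)^{-1},
\]
where the last step uses $c(T_S)=\prod(1+D_i)$. By Riemann--Roch, the integral in the statement is the degree of $\ch(F)e^\xi$.
\end{proof}

Let $H$ be a nonzero nef class. The slope of a nonzero torsion-free sheaf $F$ is $c_1(F)\cdot H/\rk F$, and $F$ is \textbf{$H$-semistable} if no nonzero subsheaf has larger slope.

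\begin{coro}[Bogomolov's inequality]\label{bogomolov}
If $F$ is $H$-semistable of rank $r$, then $2\ch_2(F)\leq c_1(F)^2/r$.
\end{coro}

\begin{proof}
Choose $\xi$ in the class $-c_1(F)/r$. For $\theta$ in the interior of a chamber we have $0<f_i<1$ for all $i$. The numbers $D_i\cdot H$ are nonnegative and not all zero. Hence the semistable sheaf $F\otimes A^\xi_\theta$ has slope $-\sum f_iD_i\cdot H$, which lies strictly between $K\cdot H$ and $0$. So it admits no nonzero map from $\cO_S$ or to $\omega_S$. By Serre duality, its Euler characteristic is $-h^1\leq0$. Now apply Proposition \ref{average}.
\end{proof}

\subsection{The complex of a square chamber}
Suppose that $N=\ZZ^2$ and that the fan of $S$ refines the fan of $\PP^1\times\PP^1$. Let $\lambda,\mu$ be the coordinates on the torus. For $c\in\k^\times$, we call the fiber $\{\mu=c\}$ a \textbf{horizontal curve} and the fiber $\{\lambda=c\}$ a \textbf{vertical curve}. These are copies of $\PP^1$. Their classes $\ell$ and $\ell'$, respectively, satisfy $\ell^2=\ell'^2=0$ and $\ell\cdot\ell'=1$.

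\begin{prop}\label{surface}
A null bundle $E$ on $S$ which is trivial on one horizontal curve and on one vertical curve is trivial.
\end{prop}

\begin{proof}
For $\PP^1\times\PP^1$ and $\xi=0$, the torus $M_\RR/M$ consists of a square, two edges and a vertex. The conic sheaves of these four cells form the Koszul resolution of a point $x$ of the open orbit:
\begin{equation}\label{koszul}
0\to\cO(-1,-1)\to\cO(-1,0)\oplus\cO(0,-1)\to\cO\to\k(x)\to0.
\end{equation}
(Compare \cite[\S5]{FMS19}, and \cite{HHL24} for such complexes on general toric varieties.) The sequence stays exact after pulling back to $S$.

Let $A$ be the pullback of one of the three nontrivial line bundles in \eqref{koszul}. Both $A$ and $\omega_S\otimes A^{-1}$ have degree $-1$ on the curves of one of our two families. Triviality on $\PP^1$ is an open condition, so $E$ is trivial on the general curve of that family. Thus $E\otimes A$ and $E^\vee\otimes\omega_S\otimes A^{-1}$ have no sections. Since $E$ is null, $\chi(E\otimes A)=\rk(E)\chi(A)=0$. Hence $E\otimes A$ has no cohomology at all.

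Tensoring \eqref{koszul} with $E$ now shows that $H^0(E)\to E_x$ is an isomorphism. So $H^0(E)\otimes\cO_S\to E$ is generically an isomorphism. Its determinant vanishes on an effective divisor which is numerically zero, and therefore empty.
\end{proof}

\section{Splitting Types}\label{splitting}

Throughout this section, $E$ is a null bundle of rank $r$ on a complete toric variety $X$. Our goal is the following criterion.

\begin{thm}\label{rigid}
Let $N=\ZZ^3$, and suppose that each of the three pairs of vectors
\begin{equation}\label{pairs}
(\pm21,5,0),\qquad(0,\pm21,5),\qquad(5,0,\pm21)
\end{equation}
lies in some cone of the fan of $X$. Then every null bundle on $X$ is trivial.
\end{thm}

For $u\in N$, the map $(t,\lambda)\mapsto u(\lambda)t$ extends to a morphism $c_u\colon T\times\PP^1\to X$. Let $c_{u,t}$ be its restriction to $\{t\}\times\PP^1$. For $t$ in a dense open subset of $T$, we have $c_{u,t}^*E\cong\bigoplus\cO(a_i)$ with $a_1\geq\dots\geq a_r$ independent of $t$. Define
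\[
\nu(u)=(a_1^2+\dots+a_r^2)^{1/2}.
\]
Note that $\sum a_i=0$, and that $\nu(mu)=m\,\nu(u)$ for positive integers $m$.

Similarly, for $u,v\in N$ and $t\in T$, the map $(\lambda,\mu)\mapsto u(\lambda)v(\mu)t$ extends to a morphism
\begin{equation}\label{phi}
\varphi\colon S\to X
\end{equation}
from any smooth complete toric surface $S$ whose fan in $\RR^2$ is fine enough. It restricts to maps of the form $c_{u,t'}$ on horizontal curves, and $c_{v,t'}$ on vertical curves.

\subsection{The Contraction Lemma}

\begin{lemma}[The Contraction Lemma]\label{contraction}
If $v+u$ and $v-u$ lie in a common cone $\sigma$ of the fan of $X$, then $\nu(u)\leq4\,\nu(v)$.
\end{lemma}

\begin{proof}
Let $(a_i)$ and $(b_i)$ be the general splitting types for $u$ and $v$. Take $t$ general in \eqref{phi}, so that these are the splitting types of $\varphi^*E$ on the general horizontal and the general vertical curve.

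Let $S_0$ be the smooth toric surface with rays $(\pm1,0)$, $(0,\pm1)$, $(\pm1,1)$, and choose $S$ to dominate $S_0$. Let $\gamma$ be the total transform in $S$ of the curve of the ray $(0,1)$ in $S_0$. Then
\[
\gamma^2=-2,\qquad\gamma\cdot\ell=0,\qquad\gamma\cdot\ell'=1.
\]
The components of the effective divisor $\gamma$ correspond to rays strictly between $(1,1)$ and $(-1,1)$. They are mapped into the affine variety $U_\sigma$, and so they are contracted by $\varphi$.

By the Hodge index theorem, $|\eta|^2=-\eta^2$ defines a Euclidean norm on the orthogonal complement of $\ell$ and $\ell'$ in $\Pic(S)_\RR$. The class $\gamma-\ell$ lies in this complement and has norm $\sqrt2$.

Extend the Harder--Narasimhan filtration on the generic fiber of $\mu\colon S\to\PP^1$ to a filtration by saturated subsheaves
\[
0=E_0\subset E_1\subset\dots\subset E_m=\varphi^*E.
\]
The quotient $F_j=E_j/E_{j-1}$ is torsion-free and restricts to $\cO(\alpha_j)^{r_j}$ on the generic fiber, where $\alpha_1>\dots>\alpha_m$. In particular $F_j$ is $\ell$-semistable, and $\sum r_j\alpha_j^2=\nu(u)^2$. Write
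\[
c_1(F_j)/r_j=\alpha_j\ell'+\beta_j\ell+\eta_j,\qquad\text{with }\eta_j\cdot\ell=\eta_j\cdot\ell'=0.
\]
Since $c_1(\varphi^*E)=0$, the class $P=\sum_j\alpha_jc_1(F_j)$ can be rewritten as
\begin{equation}\label{P}
P=\sum_{j<m}(\alpha_j-\alpha_{j+1})\,c_1(E_j),
\end{equation}
with positive coefficients. We make three estimates.

First, summing Corollary \ref{bogomolov} over $j$ gives $0=2\ch_2(\varphi^*E)\leq\sum r_j(2\alpha_j\beta_j-|\eta_j|^2)$. That is,
\begin{equation}\label{one}
\sum r_j|\eta_j|^2\leq2\,P\cdot\ell'.
\end{equation}

Second, each $E_j$ is a subbundle outside a finite set. Its degree on a general vertical curve is therefore at most $b_1+\dots+b_{\rk E_j}$. By \eqref{P} and summation by parts,
\begin{equation}\label{two}
P\cdot\ell'\leq\sum a_ib_i\leq\nu(u)\nu(v).
\end{equation}

Third, let $C$ be a component of $\gamma$. The map $\det E_j\to\bigwedge^{\rk E_j}\varphi^*E$ is nonzero at the generic point of $C$, and its target is trivial on $C$. So $c_1(E_j)\cdot C\leq0$, and \eqref{P} gives $P\cdot\gamma\leq0$. By the Cauchy--Schwarz inequality,
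\[
\nu(u)^2=P\cdot\ell\leq-P\cdot(\gamma-\ell)=-\sum r_j\alpha_j\,\eta_j\cdot(\gamma-\ell)\leq\sqrt2\,\nu(u)\Big(\sum r_j|\eta_j|^2\Big)^{1/2}.
\]
Thus $\nu(u)^2\leq2\sum r_j|\eta_j|^2$. Together with \eqref{one} and \eqref{two}, this yields $\nu(u)^2\leq4\,\nu(u)\nu(v)$.
\end{proof}

\subsection{From curves to the whole variety}
The next statement is a toric relative of the triviality criterion of Biswas and dos Santos \cite{BdS09}.

\begin{prop}\label{trivial}
If $\nu(e_i)=0$ for a basis $e_1,\dots,e_d$ of $N$, then $E$ is trivial.
\end{prop}

\begin{proof}
Call a pair $(u,t)\in N\times T$ \emph{good} if $c_{u,t}^*E$ is trivial. If $(u,t)$ and $(v,t)$ are good, then $E$ pulls back to a trivial bundle under \eqref{phi}, by Proposition \ref{surface}. In that case $(w,t')$ is good for all $w\in\ZZ u+\ZZ v$ and all $t'\in u(\Gm)v(\Gm)t$. By hypothesis, there is a $t$ with every $(e_i,t)$ good. So $(u,t)$ is good for all $u$. This property of $t$ is preserved under translation by each subgroup $e_i(\Gm)$, so every pair is good.

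By cohomology and base change, there is then a unique isomorphism
\[
\tau_u\colon\mathrm{pr}_T^*(E|_T)\xrightarrow{\ \sim\ }c_u^*E
\]
on $T\times\PP^1$ which is the identity at $\lambda=1$. For $\lambda\in\Gm$, it gives isomorphisms $\tau_u(\lambda)\colon E_t\to E_{u(\lambda)t}$. Along each surface \eqref{phi}, these agree with the identifications coming from the global trivialization of $\varphi^*E$. It follows that they commute with each other and satisfy
\[
\tau_u(\lambda\lambda')=\tau_u(\lambda)\tau_u(\lambda'),\qquad\tau_{u+v}(\lambda)=\tau_u(\lambda)\tau_v(\lambda).
\]
Applying $\tau_{e_1}(\lambda_1)\cdots\tau_{e_d}(\lambda_d)$ to a basis of the fiber at $1\in T$, we obtain a frame $s_1,\dots,s_r$ of $E|_T$ which is preserved by every $\tau_u(\lambda)$. In other words, $c_u^*s_i=\tau_u(\mathrm{pr}_T^*s_i)$ on $T\times\Gm$. So the $c_u^*s_i$ extend to a frame on $T\times\PP^1$.

If $u$ is the primitive generator of a ray $\rho$ of the fan, then $c_u\colon T\times\mathbb A^1\to U_\rho$ is faithfully flat. Hence the $s_i$ extend to a frame on $U_\rho$. The sets $U_\rho$ cover the normal variety $X$ outside codimension two, so the frame extends to $X$.
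\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Apply the Contraction Lemma with $u=21e_i$ and $v=5e_{i+1}$, with indices modulo three. We get $21\,\nu(e_i)\leq20\,\nu(e_{i+1})$ for all $i$. Thus all $\nu(e_i)$ vanish, and Proposition \ref{trivial} applies.
\end{proof}

\section{A Threefold with Only Trivial Toric Bundles}\label{threefold}

\subsection{The fan}
Let $N=\ZZ^3$, with coordinates $x_1,x_2,x_3$. Allowing all choices of signs, define
\begin{align*}
\sigma_1&=\operatorname{Cone}\{(21,\pm5,\pm1),\ (5,\pm1,\pm21)\},\\
\sigma_2&=\operatorname{Cone}\{(\pm1,21,\pm5),\ (\pm21,5,\pm1)\},\\
\sigma_3&=\operatorname{Cone}\{(\pm5,\pm1,21),\ (\pm1,\pm21,5)\},\\
\delta&=\operatorname{Cone}\{(21,5,1),\ (1,21,5),\ (5,1,21)\}.
\end{align*}
Let $\Sigma$ consist of the six cones $\pm\sigma_i$, the eight images of $\delta$ under the group $\{\pm1\}^3$ of sign changes, and all their faces. This collection is preserved by sign changes and by cyclic permutations of the coordinates. Combinatorially, it is a truncated cube.

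\begin{lemma}
The collection $\Sigma$ is a complete fan.
\end{lemma}

\begin{proof}
The slice $x_1=1$ of $\sigma_1$ is the convex hull of $(\pm\frac5{21},\pm\frac1{21})$ and $(\pm\frac15,\pm\frac{21}5)$. This is an octagon, because $\frac5{21}>\frac15$ and $\frac1{21}<\frac{21}5$. Its sides give the description
\[
\sigma_1=\{21|x_2|\leq5x_1,\quad5|x_3|\leq21x_1,\quad109|x_2|+|x_3|\leq26x_1\}.
\]
The plane $5x_1=21x_2$ separates $\sigma_1$ from $\sigma_2$, and meets each in the face spanned by $(21,5,\pm1)$. The plane $26x_1=109x_2+x_3$ separates $\sigma_1$ from $\delta$, and meets each in the face spanned by $(21,5,1)$ and $(5,1,21)$. The cone $-\sigma_1$ meets $\sigma_1$ and $\delta$ only at the origin, and distinct images of $\delta$ also meet only there. Up to symmetry these are all the pairs of maximal cones, so $\Sigma$ is a fan. Every two-dimensional cone lies in two maximal cones, so $\Sigma$ is complete.
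\end{proof}

From now on, $X$ denotes the toric threefold of $\Sigma$. The pairs \eqref{pairs} lie in $\sigma_2$, $\sigma_3$ and $\sigma_1$ respectively, so Theorem \ref{rigid} applies to $X$.

\subsection{Weights at the fixed points}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $E$ be a toric vector bundle on $X$. Sign changes induce automorphisms of $X$ which normalize $T$, so
\[
E'=\bigoplus_{g\in\{\pm1\}^3}g^*E
\]
is again a toric vector bundle. A direct summand of a trivial bundle on a complete variety is trivial. By Theorem \ref{rigid}, it is therefore enough to show that $E'$ is null.

For $j=1,2$ and a maximal cone $\sigma$, let $p_j^\sigma=\sum w^j$, summed over the weights of $E'$ at the fixed point of $\sigma$. This is a polynomial function on $N_\RR$. If two maximal cones share a face, then the subtorus spanned by that face acts trivially on its orbit closure, and so acts on the fibers of $E'$ there with constant weights. Hence the two polynomials agree on the span of the face. By construction, the collection $(p^\sigma_j)$ is invariant under sign changes. In particular, we can write
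\[
p_1^{\sigma_i}=c_ix_i,\qquad p_2^{\sigma_i}=q_{i1}x_1^2+q_{i2}x_2^2+q_{i3}x_3^2.
\]

The span of $\sigma_1\cap\sigma_2$ contains $(21,5,0)$ and $(0,0,1)$. Evaluating at these points gives
\[
21c_1=5c_2,\qquad q_{13}=q_{23},\qquad441(q_{11}-q_{21})=25(q_{22}-q_{12}),
\]
and the same holds after cyclically permuting the indices. The first set of equations forces $c_1=c_2=c_3=0$. By the second, the number $d_i=q_{ii}-q_{hi}$ does not depend on the choice of $h\neq i$. The third then reads $441d_i=25d_{i+1}$, so all $d_i$ vanish.

Thus on the six cones $\pm\sigma_i$, the polynomial $p_1^\sigma$ is zero and $p_2^\sigma$ is one fixed quadratic form $q$. For a triangular cone $\sigma$, the polynomials $p_1^\sigma$ and $p_2^\sigma-q$ vanish on three distinct planes, so they are zero too. By Lemma \ref{localization}, $E'$ is null.
\end{proof}

The ideal sheaf of a fixed point of $X$ is equivariant and has no nonzero global sections. So it is not a quotient of a toric vector bundle, and $[X/T]$ does not have the resolution property.

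\section{Resolving Coherent Sheaves}\label{resolving}

We now construct enough vector bundles on $X$ when equivariance is not required.

\begin{lemma}\label{small}
There are a projective toric threefold $X'$ and a birational toric morphism $\pi\colon X'\to X$, which is an isomorphism away from the fixed points of $X$ and has fibers of dimension at most one.
\end{lemma}

\begin{proof}
The $24$ ray generators of $\Sigma$ have the same length, so each is a vertex of their convex hull. The fan $\Sigma'$ over the faces of this polytope is projective and has the same rays as $\Sigma$. The cone $\delta$ lies over the face $x_1+x_2+x_3=27$, and $\sigma_1\cap\sigma_2$ lies over an edge of the rectangular face $x_1=21$. By symmetry, every cone of $\Sigma$ of dimension at most two belongs to $\Sigma'$. Hence $\Sigma'$ refines $\Sigma$, subdividing only maximal cones and adding no rays.
\end{proof}

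Let $\Gamma\subset X'$ be the scheme-theoretic preimage of the reduced set of fixed points, and let $I$ be its ideal sheaf. We have $R\pi_*\cO_{X'}=\cO_X$, as for any proper birational toric morphism \cite[\S3.5]{Ful93}. Since $R^2\pi_*I=0$, it follows that $H^1(\cO_\Gamma)=0$.

\begin{lemma}\label{descent}
A vector bundle $E$ on $X'$ which is trivial on $\Gamma$ is the pullback of a vector bundle on $X$.
\end{lemma}

\begin{proof}
Each sheaf $E\otimes I^n/I^{n+1}$ is a quotient of a free $\cO_\Gamma$-module. As $\dim\Gamma\leq1$, its $H^1$ vanishes. By the theorem on formal functions, a frame of $E$ on the fiber over a fixed point $p$ lifts to the stalk $(\pi_*E)_p$. Since $\pi$ is proper, the lifts form a frame over some neighborhood of $p$. So $\pi_*E$ is locally free and $\pi^*\pi_*E=E$.
\end{proof}

\begin{prop}\label{ideal}
For every coherent ideal $J\subset\cO_X$, there are a vector bundle $E_0$ on $X$ and a map $E_0\to\cO_X$ whose image has the same zero set as $J$.
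\end{prop}

\begin{proof}
Put $L=J\cO_{X'}$. We will construct a surjection $E\to L$, where $E$ is a vector bundle which is trivial on $\Gamma$. This suffices: by Lemma \ref{descent}, the composite $E\to\cO_{X'}$ is pulled back from a map $E_0\to\cO_X$, which has the required property because $\pi$ is surjective.

The sheaf $L|_\Gamma=L/IL$ is a quotient of $(\pi^*J)|_\Gamma$, so it is generated by global sections $s_1,\dots,s_r$. Choose a very ample $\cO(1)$ on $X'$ such that $IL(1)$ is globally generated and $H^1(IL(1))=0$. Choose sections $f,g$ of $\cO(1)$ with no common zero on $\Gamma$. Lifting each $fs_i$ and $gs_i$ to a section of $L(1)$ defines a map
\[
\psi\colon V=\cO(-1)^{2r}\to L.
\]
We may append zeros to the list $(s_i)$, lifting them to arbitrary sections of $IL(1)$. In this way we arrange that $\psi$ is surjective, and that $r\geq3+\dim(L\otimes\k(y))$ for all $y\in X'$.

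On $\Gamma$, the sum of $r$ Koszul complexes of $f,g$ is an exact sequence
\begin{equation}\label{gamma}
0\to\cO_\Gamma(-2)^r\xrightarrow{\ \iota\ }V|_\Gamma\to\cO_\Gamma^r\to0,
\end{equation}
and $\psi|_\Gamma$ factors through $\cO_\Gamma^r$. Let $Q=\ker\psi$. Let $\overline Q$ and $Q'$ be the image and the kernel of $Q\to V|_\Gamma$. Then $\overline Q=\ker(\psi|_\Gamma)$ contains the image of $\iota$.

Choose $b\geq3$ so large that $Q'(b)$ is globally generated and $H^1(Q'(b))=0$. The map $f^{b-2}\iota\colon\cO_\Gamma(-b)^r\to\overline Q$ then lifts to a map
\[
\alpha\colon\cO(-b)^r\to Q,
\]
and the lifts form an affine space under $\Hom(\cO(-b)^r,Q')$. For a closed point $y\notin\Gamma$, let $W_y$ be the image of $Q$ in the fiber $V_y$. Then $\dim W_y\geq r+3$, and evaluation at $y$ maps the space of lifts onto $\Hom(\k^r,W_y)$. There, the non-injective maps have codimension at least four. Since $\dim X'=3$, a general lift $\alpha$ is injective on all fibers outside $\Gamma$, as a map to $V$. For such a lift, define
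\[
E=\operatorname{coker}\Big((\alpha,g^2)\colon\cO(-b)^r\longrightarrow V\oplus\cO(2-b)^r\Big).
\]

On $\Gamma$, this map factors through the subbundle $\cO_\Gamma(-2)^r\oplus\cO_\Gamma(2-b)^r$, where it is given by $(f^{b-2},g^2)$. The latter map is injective on fibers and has cokernel $\cO_\Gamma^r$. So $E$ is a vector bundle on $X'$, and by \eqref{gamma} its restriction to $\Gamma$ is an extension of $\cO_\Gamma^r$ by $\cO_\Gamma^r$. The extension splits because $H^1(\cO_\Gamma)=0$. Finally, $(\psi,0)$ induces a surjection $E\to L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $F$ be a coherent sheaf on $X$, and let $U$ be an affine open set. By Proposition \ref{ideal}, some vector bundle $E_0$ surjects onto an ideal $J'$ with zero set $X\smallsetminus U$. Any section of $F$ over $U$ extends to a map $(J')^n\to F$ for large $n$. It therefore lies in the image of a map $E_0^{\otimes n}\to F$. Summing such maps over generators of $F$ on the members of a finite affine cover, we obtain a surjection from a vector bundle onto $F$.
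\end{proof}

\begin{rem}\label{payne}
With $H=c_1(\cO(1))$, the bundle $E$ above has $c_1(E)=0$ and $\ch_2(E)=r(3-2b)H^2\neq0$. By Theorem \ref{main}(1), the forgetful map $K^0_T(X)\to K^0(X)$ on Grothendieck groups of vector bundles is thus not surjective. The introduction of the arXiv version of \cite{Pay09} uses the surjectivity of this map, which holds for smooth varieties, to argue that a complete toric variety with the resolution property has nontrivial toric vector bundles. Theorem \ref{main} shows that this implication fails for singular varieties.
\end{rem}

\section{Schemes with an Ample Family of Line Bundles}\label{divisorial}

This section proves Theorem \ref{groups} in three parts, as Propositions \ref{character}, \ref{unipotent} and \ref{semisimple}. The first two cover statement (1), since a connected reductive group which is not semisimple has a nontrivial character.

We need a simplicial version of $X$. Add to $\Sigma$ the twelve rays through the cyclic permutations of $(\pm21,\pm5,0)$; they bisect the walls between octagonal cones. Cut each octagonal cone in two along the cone spanned by the corresponding pair in \eqref{pairs}, or by its negative. Then triangulate each half, using all the rays on its boundary and no others. Let $Y$ be the resulting complete simplicial toric threefold.

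Theorem \ref{rigid} applies to $Y$. Moreover, the complement of each chart $U_\sigma\subset Y$ is the support of an effective Cartier divisor, so $Y$ has an ample family of line bundles.

\begin{lemma}\label{failure}
Let $G$ act on a scheme $Z$ containing $Y$ as a closed subscheme, and fix some point $y\in Y$. If every equivariant vector bundle on $Z$ restricts to a null bundle on $Y$, and $y$ is a fixed point of $G$, then $[Z/G]$ does not have the resolution property.
\end{lemma}

\begin{proof}
Suppose that an equivariant bundle surjects onto the ideal of $y$ in $\cO_Z$. Its restriction to $Y$ is trivial by Theorem \ref{rigid}, and surjects onto the ideal of $y$ in $\cO_Y$. But this ideal has no nonzero global sections.
\end{proof}

\subsection{Groups with a character}

\begin{prop}\label{character}
Theorem \ref{groups}(1) holds if $G$ has a nontrivial character $\chi$.
\end{prop}

\begin{proof}
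Choose a one-parameter subgroup of $T$ with finitely many fixed points on a toric resolution of $Y$, and let $G$ act on $Y$ through $\chi$ and this subgroup. Form $Z$ by gluing the $T$-fixed points of $Y$ to distinct points of a curve $C\cong\PP^1$ on which $G$ acts trivially. This pushout along closed immersions is a reduced proper scheme with an action of $G$.

For a maximal cone $\sigma$, choose a section of a line bundle on $Y$ whose nonvanishing locus is $U_\sigma$. Choose a section of a line bundle on $C$ which vanishes exactly at the gluing points outside $U_\sigma$. The two line bundles can be glued so that these sections match. The nonvanishing loci of the resulting sections are affine and cover $Z$. So $Z$ has an ample family of line bundles.

Let $T'\cong\Gm$ be a subgroup of $G$ on which $\chi$ is nontrivial. For an equivariant bundle on $Z$, the weights of $T'$ on the fibers are constant along $C$. They are therefore the same at all $T$-fixed points of $Y$. Now apply Lemmas \ref{localization} and \ref{failure}.
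\end{proof}

\subsection{Non-reductive groups}

\begin{prop}\label{unipotent}
Theorem \ref{groups}(1) holds if $\operatorname{char}\k=0$ and $G$ is not reductive.
\end{prop}

\begin{proof}
Take a Levi decomposition $G=U\rtimes H$. The vector space $V=U/[U,U]$ is a nonzero representation of $G$ on which $U$ acts trivially. The projection $c\colon G\to V$ is a cocycle, and $c(U)=V$. Let $Z$ be the split square-zero extension of $Y$ with structure sheaf $\cO_Y\oplus(\Omega^1_Y\otimes V)$, and let $G$ act on this sheaf by
\[
g\cdot(f,m)=\big(f,\ gm+df\otimes c(g)\big).
\]
The scheme $Z$ is finite over $Y$, so it is proper and has an ample family of line bundles. The action on $Y\subset Z$ is trivial.

Let $\mathcal E$ be a vector bundle on $Z$ with transition matrices $(h_{ij},m_{ij})$, and put $E=\mathcal E|_Y$. The cocycles $m_{ij}h_{ij}^{-1}$ and $dh_{ij}\,h_{ij}^{-1}$ define classes
\[
\xi(\mathcal E)\in H^1(Y,\mathcal End(E)\otimes\Omega^1_Y)\otimes V,\qquad\at(E)\in H^1(Y,\mathcal End(E)\otimes\Omega^1_Y),
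\]
the second being the Atiyah class. Both are independent of the choice of local frames. Hence
\[
\tr\xi(\mathcal E)\in H^1(\Omega^1_Y)\otimes V\quad\text{and}\quad\tr\big(\xi(\mathcal E)\wedge\at(E)\big)\in H^2(\Omega^2_Y)\otimes V
\]
depend only on the isomorphism class of $\mathcal E$.

Applying $g\in U$ to the transition matrices adds $\at(E)\otimes c(g)$ to $\xi(\mathcal E)$. If $\mathcal E$ is equivariant, its isomorphism class is unchanged. Taking $c(g)\neq0$, we find that $\tr\at(E)=0$ and $\tr(\at(E)\wedge\at(E))=0$. On pulling back to a smooth projective curve or surface, these classes become nonzero multiples of $\ch_1$ and $\ch_2$ in Hodge cohomology. Since $\operatorname{char}\k=0$, the bundle $E$ is null, and Lemma \ref{failure} applies.
\end{proof}

\subsection{Semisimple groups}

\begin{prop}\label{semisimple}
Let $\operatorname{char}\k=0$, and let a connected semisimple group $G$ act on a proper scheme $Z$ with an ample family of line bundles. Then $Z$ has an ample family of equivariant line bundles. In particular, $[Z/G]$ has the resolution property.
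\end{prop}

\begin{proof}
Fix a closed point $z\in Z$, and a section $s$ of a line bundle $L$ such that $Z_s$ is an affine neighborhood of $z$. We will replace $L$ by an equivariant line bundle with such a section. The last assertion then follows from Thomason's theorem.

The Picard functor of $Z$ is represented by a group scheme locally of finite type \cite{Mur64}. Its identity component is an extension of a semiabelian variety by a vector group $W$, which is preserved by $G$. Since $G$ is rational and has only constant units, every morphism from $G$ to a semiabelian variety is constant. So $G$ preserves the affine space $[L]+W$. It acts there by affine-linear maps, and so has a fixed point $[L']=[L]+w$, by complete reducibility.

The pairs consisting of an element $g\in G$ and an isomorphism $g^*L'\cong L'$ form a linear algebraic group. It is an extension of $G$ by the commutative group $H^0(\cO_Z)^\times$. The derived subgroup of a Levi factor maps onto $G$ with finite kernel. This kernel acts trivially on some power of $L'$, so that power is $G$-equivariant.

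It remains to find a section. The homomorphism $t\mapsto tw$ comes from a line bundle $\mathcal N$ on $Z\times\mathbb A^1$, because the obstruction lies in the Brauer group of the affine line over the Artinian ring $H^0(\cO_Z)$, which vanishes by Tsen's theorem. On the affine scheme $Z_s\times\mathbb A^1$, choose a section $h$ of $\mathcal N$ which does not vanish at $(z,0)$. For some $m$, the section $s^mh$ extends to $Z\times\mathbb A^1$. As $\operatorname{char}\k=0$, there is an integer $n>m$ with $h(z,n)\neq0$. The restriction of $s^nh$ to $t=n$ is a section $s'$ of
\[
L^{\otimes n}\otimes\mathcal N|_{t=n}\cong(L')^{\otimes n},
\]
and $z\in Z_{s'}\subset Z_s$. The set $Z_{s'}$ is affine, being the nonvanishing locus of a section of a line bundle on the affine scheme $Z_s$. A suitable power of $s'$ is the required section.
\end{proof}

\end{document}
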